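\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HM}{\mathcal{H}^d}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\cB}{\overline{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mr}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Uniform rectifiability at the boundary of\\ sliding quasiminimal sets in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
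\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{\emph{2020 Mathematics Subject Classification:} 49Q20, 28A75, 49Q05.}
\footnotetext{\emph{Key words:} Quasiminimal sets, sliding boundary, uniform rectifiability, Lipschitz neighborhood retract, Plateau's problem.}}

\begin{abstract}
We prove that sliding quasiminimal sets of any dimension and codimension are uniformly rectifiable up to the boundary, with big pieces of Lipschitz graphs. This removes the restriction on dimensions from the boundary theory of Guy David. The boundary may be any Lipschitz neighborhood retract, with no smooth or polyhedral structure. In the same generality we prove that quasiminimality passes to limits, and that the homological Plateau problem has solutions which are uniformly rectifiable up to the boundary.
\end{abstract}

\section{Introduction}

Jean Taylor showed in \cite{Taylor} that a two dimensional almost minimal set in $\R^3$, in the sense of Almgren \cite{Almgren}, is locally $C^{1,\beta}$-equivalent to a minimal cone. In higher dimensions there is no list of minimal cones. The general structure theorem is then that of Guy David and Stephen Semmes \cite{DS00}: away from the boundary, quasiminimal sets are uniformly rectifiable and contain big pieces of Lipschitz graphs. It covers almost minimal sets, and also the minimizers for any integrand bounded above and below.

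To describe how a film is attached to its support, David introduced sliding boundary conditions \cite{DavidPlateau}. Yangqin Fang \cite{Fang} proved the analogue of Taylor's theorem for two dimensional sliding almost minimal sets which lie in a $C^{1,\alpha}$ domain of $\R^3$ and contain its boundary. Two dimensional sets bounded by a curve are studied in \cite{DavidCurve,DL,DG}.

In general dimensions the basic reference is David's monograph \cite{DavidSliding}, where the boundary pieces are bilipschitz images of unions of faces of cubes. It proves Ahlfors regularity, rectifiability and stability under limits. Uniform rectifiability is obtained there only under an additional assumption on dimensions; see its Sections 6--9. Roughly speaking, the case left open is that of a boundary piece of dimension larger than that of the set, which does not contain the set. Camille Labourie \cite{Labourie} extended the limiting theorem to minimizing sequences, for boundaries which are locally diffeomorphic to cones and locally bilipschitz equivalent to unions of faces.

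Here we prove the boundary version of the David--Semmes theorem in all dimensions. We also remove the polyhedral structure from the assumptions: Lipschitz neighborhood retracts, the usual setting of the theory of currents, are enough.

We first fix notation. Let $1\le d<n$ be integers, $U\subseteq\R^n$ an open set, $\lambda\ge1$ and $r_0>0$. Balls $B(x,r)$ are open, and $B(x,r)$ is \emph{admissible} if $\cB(x,r)\subseteq U$ and $r\le r_0$. We are given a finite family $\mathcal{L}$ of \emph{boundary pieces}, of one of the following two types.
\begin{enumerate}[label=\textbf{(\Alph*)},itemsep=0pt]
\item $\mathcal{L}$ is a chain $L_1\subseteq\dots\subseteq L_N$ of closed subsets of $\R^n$, and there is a $\lambda$-Lipschitz retraction from $\{z:\dist(z,L_j)\le r_0\}$ onto $L_j$ for each $j$.
\item There is a $\lambda$-bilipschitz map $\Psi$ from $U$ onto an open set such that each $L\in\mathcal{L}$ is the inverse image under $\Psi$ of a union of closed faces of the cubic grid of side $r_0$.
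\end{enumerate}
Type (B) is the setting of \cite{DavidSliding}. Type (A) includes every pair $L\subseteq\Omega$ of compact Lipschitz neighborhood retracts. If sets must stay in a domain $\Omega$, we count $\Omega$ among the boundary pieces.

A \emph{sliding deformation} in a ball $B$ is a family $\varphi_t:\R^n\to\R^n$, $0\le t\le1$, continuous in $(t,z)$, such that
\begin{itemize}[itemsep=0pt]
\item $\varphi_0=\id$ and $\varphi_1$ is Lipschitz;
\item $\varphi_t(B)\subseteq B$, and all the $\varphi_t$ are the identity outside a compact subset of $B$;
\item $\varphi_t(L)\subseteq L$ for every $L\in\mathcal{L}$.
\end{itemize}

\begin{definition}
Let $M\ge1$ and $h\ge0$. A relatively closed set $E\subseteq U$ of locally finite $\HM$ measure is \emph{$(M,h)$ sliding quasiminimal} if
\begin{equation}\label{eq:qm}
\HM(E\cap B)\le M\HM(\varphi_1(E\cap B))+hr^d
\end{equation}
for every admissible ball $B=B(x,r)$ and every sliding deformation in $B$. It is \emph{sliding minimal} if $M=1$ and $h=0$. Its \emph{core} $E^*$ is the support of $\HM\mr E$ in $U$.
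\end{definition}

This is weaker than the usual definitions. In \cite{DavidSliding} the comparison is made only on the set of points that move, and this implies \eqref{eq:qm} with $M+1$ in place of $M$. The almost minimal sets of \cite{Fang} satisfy \eqref{eq:qm} with $M=1$, and with $h$ as small as we wish if $r_0$ is small.

A compact set $F$ is \emph{Ahlfors regular} if $C^{-1}t^d\le\HM(F\cap B(y,t))\le Ct^d$ for all $y\in F$ and $0<t\le\diam F$. It has \emph{big pieces of Lipschitz graphs} (BPLG) if for each such ball there is a rotated graph $\Gamma$ of a $C$-Lipschitz map $\R^d\to\R^{n-d}$ with $\HM(F\cap\Gamma\cap B(y,t))\ge C^{-1}t^d$. Such a set is uniformly rectifiable \cite{DS93}.

\begin{theorem}\label{mainthm}
Let $\mathcal{L}$ be of type (A) or (B). There is $h_0>0$ with the following property. Let $E$ be $(M,h)$ sliding quasiminimal with $h\le h_0$, let $x\in E^*$, and suppose that $B(x,10r)$ is admissible. Then there is a compact Ahlfors regular set $F$ with big pieces of Lipschitz graphs such that
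\[
E^*\cap B(x,r)\subseteq F\subseteq E^*\cap\cB(x,2r).
\]
The number $h_0$ and the constants for $F$ depend only on $n$, $M$, $\lambda$ and, for type (A), $N$.
\end{theorem}

The proof also applies to limits. We call a sequence $(E_k)$ of relatively closed subsets of $U$ \emph{$(M,h)$ quasiminimizing} if
\begin{itemize}[itemsep=0pt]
\item the measures $\HM\mr E_k$ are locally finite and converge weakly in $U$ to a Radon measure $\mu$;
\item each $E_k$ satisfies \eqref{eq:qm} with a number $e_k\ge0$ added to the right-hand side, and $e_k\to0$;
\item either $h=0$, or $e_k=0$ for all $k$.
\end{itemize}
This covers both minimizing sequences and convergent sequences of quasiminimal sets.

\begin{theorem}\label{thm:limit}
Let $(E_k)$ be $(M,h)$ quasiminimizing with $h\le h_0$, and let $E=\spt\mu$. Then $\HM\mr E\le\mu$, and
\begin{equation}\label{eq:limit}
\mu(B)\le M\HM(\varphi_1(E\cap B))+hr^d
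\end{equation}
for every admissible ball $B=B(x,r)$ and every sliding deformation in $B$. In particular $E$ is $(M,h)$ sliding quasiminimal. If $M=1$ and $h=0$, then $\mu=\HM\mr E$.
\end{theorem}

Some assumption on the boundary is needed. For $d=1$, the four-corner Cantor set $L$ is sliding minimal with boundary $L$, and is purely unrectifiable. A Jordan curve $L$ of finite length is also sliding minimal with boundary $L$. It is a topological neighborhood retract, but it need not be Ahlfors regular. Nor can differentiability be expected in the conclusion, since any bilipschitz $d$-sphere $L$ is of type (A) and is sliding minimal.

We do not run the argument of \cite{DS00} on $E$, where the boundary gets in the way. We show that $E$ cannot be collapsed by maps of small displacement, whether or not they respect the boundary. We then deduce that $E$ has large intersections with limits of quasiminimal sets that have no boundary constraint, and apply \cite{DS00} to those sets.

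The tools have antecedents. Retractions near the boundary are used in \cite[Section 3]{DavidSliding} and \cite{Labourie}. Producing quasiminimal sets by a penalized minimization among polyhedral sets is an idea of \cite[Chapter 11]{DS00} and \cite{David04}, used also in \cite{Villa}. Working with weak limits of measures comes from \cite{DGM,DDG,Labourie}.

As an application, Theorem \ref{thm:plateau} gives solutions of the homological Plateau problem that are uniformly rectifiable up to the boundary. We do not obtain a local parameterization by cones as in \cite{Fang}. For the sliding Plateau problem itself, we do not claim that the limit of a minimizing sequence is a competitor.

\section{Retractions onto the boundary}

The following lemma is the only place where (A) or (B) is used.

\begin{lemma}\label{le:retract}
There is $\Lambda\ge1$, depending only on $n$, $\lambda$ and (for type (A)) $N$, with the following property. If $\Lambda\delta\le r_0$ and $\cB(x,s+3\Lambda\delta)\subseteq U$, there is a continuous family $\rho_t:\R^n\to\R^n$, $0\le t\le1$, such that for all $L\in\mathcal{L}$:
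\begin{enumerate}[label=\emph{(\arabic*)},itemsep=0pt]
\item $\rho_0=\id$, $\rho_t(L)\subseteq L$, $|\rho_t-\id|\le\Lambda\delta$, and $\rho_t(z)=z$ for $|z-x|\ge s+\Lambda\delta$;
\item $\rho_1$ is $\Lambda$-Lipschitz, and $\rho_1(z)\in L$ whenever $z\in\cB(x,s)$ and $\dist(z,L)\le\delta$;
\item for each $z$ there is $\delta_z>0$, independent of $x$ and $s$, such that $\rho_1(z)=z$ when $\delta<\delta_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For type (A) we argue by induction on $N$, and prove in addition that $\rho_t=\id$ on $L_1$. Let $\pi$ be the retraction onto $L_1$. Put
\[
\theta(z)=\min\Big\{1,\big(2-\delta^{-1}\dist(z,L_1\cap\cB(x,s+\delta))\big)_+\Big\},\qquad
\sigma_t(z)=z+t\theta(z)(\pi(z)-z),
\]
with $\sigma_t(z)=z$ where $\theta(z)=0$. We have $|\pi(z)-z|\le(1+\lambda)\dist(z,L_1)$. Hence $\sigma_t$ is $7\lambda$-Lipschitz and moves points by at most $4\lambda\delta$. It moves only points of $\cB(x,s+3\delta)$ with $0<\dist(z,L_1)<2\delta$. If $N=1$ we take $\rho_t=\sigma_t$.

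If $N>1$, let $\rho'_t$ be the family for $L_2\subseteq\dots\subseteq L_N$, with parameters $s+7\lambda\delta$ and $5\lambda\delta$. Let $\rho_t$ be the homotopy $\rho'_t$ followed by the homotopy $\rho'_1\circ\sigma_t$. Both fix $L_1$ pointwise, because $\rho'_t$ fixes $L_2$. Let $j\ge2$ and $\dist(z,L_j)\le\delta$. If $z\in\cB(x,s+3\delta)$, then $\sigma_t(z)$ lies in $\cB(x,s+7\lambda\delta)$ and within $5\lambda\delta$ of $L_j$, so $\rho_1'(\sigma_t(z))\in L_j$. Other points are fixed by $\sigma_t$. This gives (1) and (2), and (3) is inherited from $\sigma_1$ and $\rho'_1$.

For type (B), put $a=\lambda\delta$. Let $g:\R\to\R$ be equal to $mr_0$ on $[mr_0-a,mr_0+a]$ for $m\in\mathbb{Z}$, equal to the identity at distance at least $2a$ from $r_0\mathbb{Z}$, and affine on the remaining intervals. The map $G(w)=(g(w_1),\dots,g(w_n))$ is $2$-Lipschitz and sends the closed $a$-neighborhood of each face into that face. Put
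\[
\sigma_t(w)=w+t\big(1-a^{-1}\dist(w,\Psi(\cB(x,s)))\big)_+(G(w)-w).
\]
These maps preserve every face, since faces are convex. By invariance of domain, $\Psi(U)$ contains the open $3\Lambda\delta/\lambda$-neighborhood of $\Psi(\cB(x,s))$. For $\Lambda$ large we may therefore take $\rho_t=\Psi^{-1}\circ\sigma_t\circ\Psi$, extended by the identity.
\end{proof}

\begin{lemma}\label{le:correct}
Let $x,s,\delta,\rho_t$ be as in Lemma \ref{le:retract}. Let $f:\R^n\to\R^n$ be Lipschitz, equal to the identity outside $B(x,s)$, with $f(\cB(x,s))\subseteq\cB(x,s)$ and $|f-\id|\le\delta$. Then $\rho_1\circ f$ is the final map of a sliding deformation in $B(x,s+3\Lambda\delta)$.
\end{lemma}
\begin{proof}
Follow $\rho_t$ by $\rho_1\circ((1-t)\id+tf)$. If $z\in L\cap\cB(x,s)$, then $(1-t)z+tf(z)$ lies in $\cB(x,s)$ and within $\delta$ of $L$, so $\rho_1$ sends it into $L$. Points of $L$ outside this ball are fixed by $f$, and $\rho_1(L)\subseteq L$. The other requirements follow from (1).
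\end{proof}

Note that the correction multiplies the measure of any image by at most $\Lambda^d$, however large $\Lip f$ may be.

\section{Comparison with polyhedral sets}

Until the end of Section \ref{sec:limit}, $(E_k)$ is an $(M,h)$ quasiminimizing sequence with $h\le h_0\le1$. We write $\mu_k=\HM\mr E_k$ and $E=\spt\mu$. A single quasiminimal set is treated as a constant sequence, and then $E$ is its core. Constants depend only on $n$, $M$ and $\Lambda$, and $h_0$ will be decreased finitely many times.

Cubes and faces are closed. Given a cubic grid, $\Sk^j$ denotes the union of its $j$-dimensional faces. For a face $T$, we write $\widehat T$ for the union of the cubes that meet $T$. We use Federer--Fleming projections in the following form.

\begin{lemma}\label{le:FF}
Let $V$ be the interior of a finite union of cubes of a grid. Let $A\subseteq\overline V$ be compact with $\HM(A)<\infty$, and let $A'\subseteq A$ be $\sigma$-compact. There are Lipschitz maps $f,g:\R^n\to\R^n$ which send each face into itself and are the identity outside $V$, such that:
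\begin{enumerate}[label=\emph{(\arabic*)},itemsep=0pt]
\item $f=\id$ on $\Sk^d$, and $f(A)\subseteq\Sk^d\cup\partial V$;
\item $\HM(f(A'\cap Q))\le C_0\HM(A'\cap Q)$ for each cube $Q$, where $C_0=C_0(n)$;
\item $g$ fixes each point of $f(A)$ or sends it into $\Sk^{d-1}$;
\item $g(f(A))\cap V$ lies in the union of $\Sk^{d-1}$ and of the $d$-faces contained in $f(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $f$ is the one built in \cite[Proposition 3.1]{DS00}, with the centers chosen for $A'$. For $j=n,\dots,d+1$, project radially onto the boundary in each $j$-face that meets $V$, from a center $a$ in the middle half of the face. The current image of $A$ is compact and null in that face, so almost every $a$ avoids it. If the side is $\varepsilon$, the local Lipschitz constant at $z$ is at most $C\varepsilon/|z-a|$. Its $d$-th power has bounded average in $a$, because $j>d$. By Chebyshev's inequality we can choose $a$ so that the measures of the current images of the at most $2^n$ relevant sets $A'\cap Q$ grow by a bounded factor. Each projection is made Lipschitz near its center and extended to the higher dimensional faces by coning.

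For $g$, do the same in each $d$-face that meets $V$ and is not contained in the compact set $f(A)$, using an interior center outside $f(A)$.
\end{proof}

Given a grid $\mathcal{R}$, call a Lipschitz map \emph{$\mathcal{R}$-cellular} if it sends each cube of $\mathcal{R}$ into itself and fixes the boundary of that cube pointwise. Such a map may ignore $\mathcal{L}$ completely. All of our estimates come from the next statement.

\begin{proposition}\label{pr:main}
There is a constant $C_1$ with the following property. Let $B(x,t)$ be admissible and $0<s<t$. Let $\mathcal{R}$ be a grid of side $\ell$, and $\mathcal{Q}$ a subdivision of it of side $\varepsilon\le\ell$; faces and skeleta are those of $\mathcal{Q}$. Let $p$ be a $1$-Lipschitz map of $\R^n$ with $|p-\id|\le\ell$, and put $P_k=p(E_k\cap\cB(x,t))$. Let $X$ be a finite union of $d$-faces. Suppose that every $d$-face $T\not\subseteq X$ with $\widehat T\subseteq B(x,t)$ satisfies
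\begin{equation}\label{eq:light}
\limsup_{k\to\infty}\Big[\HM(P_k\cap T)+2^nC_0\,\HM(P_k\cap\widehat T\setminus\Sk^d)\Big]<\varepsilon^d .
\end{equation}
Then, for every $\mathcal{R}$-cellular map $\psi$,
\begin{equation}\label{eq:main}
\mu(B(x,s))\le C_1\HM(\psi(X))+C_1\frac{\ell}{t-s}\,\mu(B(x,t))+ht^d .
\end{equation}
\end{proposition}
\begin{proof}
Put $K=6\sqrt n\,\Lambda$. We may assume $t-s\ge12K\ell$, since otherwise \eqref{eq:main} is trivial for $C_1\ge12K$. Consider the disjoint annuli
\[
\mathcal{A}=\{z: u-K\ell\le|z-x|\le u+K\ell\},\qquad u=s+3iK\ell,\quad i\ge1 .
\]
At least $(t-s)/(6K\ell)$ of them lie in $B(x,t)$. Fix one with
\begin{equation}\label{eq:annulus}
\mu(\mathcal{A})\le\frac{6K\ell}{t-s}\,\mu(B(x,t)),
\end{equation}
and put $B'=B(x,u+K\ell)$.

We localize $p$ and $\psi$. Let $\chi:\R^n\to[0,1]$ be $\ell^{-1}$-Lipschitz, equal to $1$ on $B(x,u-2\ell)$ and to $0$ outside $B(x,u-\ell)$. The map $p_0=\id+\chi(p-\id)$ is $2$-Lipschitz. Call a cube of $\mathcal{R}$ \emph{inner} if it lies in $B(x,u-4\sqrt n\,\ell)$, and \emph{outer} otherwise. Let $\psi_0$ be $\psi$ on the inner cubes and the identity on the outer ones.

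Let $V$ be the interior of the union of the cubes of $\mathcal{R}$ contained in $B(x,u)$. It contains the inner cubes. Apply Lemma \ref{le:FF}, for the grid $\mathcal{Q}$, to
\[
A_k=p_0(E_k\cap\overline{B'})\cap\overline V,\qquad A_k'=A_k\setminus\Sk^d .
\]
This gives maps $f_k$ and $g_k$, and we put $\Phi_k=\psi_0\circ g_k\circ f_k\circ p_0$. This map is the identity outside $B(x,u)$, preserves $\cB(x,u)$, and moves points by at most $\delta=2\sqrt n\,\ell$. Since $3\Lambda\delta=K\ell$, Lemma \ref{le:correct} and the quasiminimality of $E_k$ in $B'$ give
\begin{equation}\label{eq:test}
\mu_k(B(x,s))\le M\Lambda^d\,\HM(\Phi_k(E_k\cap B'))+ht^d+e_k .
\end{equation}

Suppose first that $z\in E_k\cap B'$ and that $p_0(z)$ lies in an inner cube $R$. Then $g_k(f_k(p_0(z)))$ lies in $\Sk^{d-1}$, or in a $d$-face $T\subseteq R$ contained in $f_k(A_k)$. For such a face, $\widehat T\subseteq B(x,u-3\ell)$, so $A_k\cap\widehat T\subseteq P_k$. As $f_k$ fixes $\Sk^d$ and preserves cubes,
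\[
\varepsilon^d=\HM(f_k(A_k)\cap T)\le\HM(P_k\cap T)+2^nC_0\,\HM(P_k\cap\widehat T\setminus\Sk^d).
\]
There are finitely many faces to consider, so \eqref{eq:light} forces $T\subseteq X$ for large $k$. Thus these points $z$ are sent by $\Phi_k$ into $\psi(X)\cup\psi(\Sk^{d-1})$, and the last set is $\HM$-null.

Now let $D_k$ be the part of $p_0(E_k\cap\overline{B'})$ lying in outer cubes. Then $D_k\subseteq p_0(E_k\cap\mathcal{A})$, because $K\ge6\sqrt n$. Since $\psi_0=\id$ on outer cubes, Lemma \ref{le:FF} gives
\[
\HM(\psi_0(g_k(f_k(D_k))))\le\HM(f_k(D_k))\le(1+2^nC_0)\HM(D_k)\le C\mu_k(\mathcal{A}).
\]
We insert the two estimates in \eqref{eq:test} and let $k\to\infty$. As $B(x,s)$ is open and $\mathcal{A}$ is compact, \eqref{eq:annulus} yields \eqref{eq:main}.
\end{proof}

Put $c_0=(1+2^nC_0)^{-1}$. We call a $d$-face $T$ \emph{heavy} if $\mu(\widehat T)\ge c_0\varepsilon^d$. For $p=\id$, a face which is not heavy satisfies \eqref{eq:light}. This proves the following.

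\begin{corollary}\label{co:heavy}
Inequality \eqref{eq:main} holds when $X$ is the union of the heavy faces $T$ with $\widehat T\subseteq B(x,t)$.
\end{corollary}

\section{Estimation of the density}

\begin{lemma}\label{le:upper}
If $B(x,2r)$ is admissible, then $\mu(B(x,r))\le Cr^d$.
\end{lemma}
\begin{proof}
Write $m(t)=\mu(B(x,t))$. For $r\le s<t\le2r$, apply Corollary \ref{co:heavy} with $\psi=\id$ and $\varepsilon=\ell=(t-s)/(2C_1)$. As $\HM(X)\le Cr^n\ell^{d-n}$, we obtain
\[
m(s)\le\tfrac12m(t)+Cr^n(t-s)^{d-n}.
\]
Iterate along $t_i=(2-q^i)r$, where $q^{n-d}=3/4$. This gives
\[
m(r)\le2^{-i}m(2r)+Cr^d\sum_{j\ge0}(2/3)^j .
\]
Since $m(2r)<\infty$, we may let $i\to\infty$.
\end{proof}

\begin{lemma}\label{le:lower}
If $h_0$ is small enough, then $\mu(B(x,r))\ge cr^d$ for every admissible ball centered on $E$.
\end{lemma}
\begin{proof}
Let $B(x,t)$ be any admissible ball, and keep the notation $m(t)$. If $c_0\ell^d>m(t)$ and $\varepsilon=\ell$, the set $X$ of Corollary \ref{co:heavy} is empty. Letting $\ell$ decrease to $(m(t)/c_0)^{1/d}$, we get
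\begin{equation}\label{eq:iso}
m(s)\le C_2\frac{m(t)^{1+1/d}}{t-s}+ht^d,\qquad 0<s<t .
\end{equation}
Let $\epsilon_0$ be a small constant, and suppose that $m(r)\le\epsilon_0r^d$.

If $h=0$, put $t_i=(1+2^{-i})r/2$. By induction, \eqref{eq:iso} gives $m(t_i)\le2^{-di}m(r)$, provided that $4C_2\epsilon_0^{1/d}\le2^{-d}$. Hence $m(r/2)=0$ and $x\notin E$.

Next suppose that the sequence is constant and $e_k=0$, so that $\mu=\HM\mr E$. If $\epsilon_0$ is small and $h_0\le4^{-d}\epsilon_0/2$, then \eqref{eq:iso} gives $m(r/2)\le\epsilon_0(r/4)^d$. For each $y\in B(x,r/4)$ we thus have $\mu(B(y,r/4))\le\epsilon_0(r/4)^d$. We may repeat the argument at $y$, and find that $\mu(B(y,t))\le4^d\epsilon_0t^d$ for all small $t$. But the upper density of a set of finite measure is at least $2^{-d}$ at almost all of its points \cite[Theorem 6.2]{Mattila}. For $\epsilon_0$ small we conclude that $\mu(B(x,r/4))=0$, so again $x\notin E$.

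Finally, suppose only that $e_k=0$ for all $k$. The previous case applies to each $E_k$. A point $x\in E$ is a limit of points $x_k\in E_k^*$, so
\[
\mu(\cB(x,r/2))\ge\limsup_k\mu_k(B(x_k,r/4))\ge\epsilon_0(r/4)^d. \qedhere
\]
\end{proof}

By the two lemmas and the usual density theorems \cite[Theorem 6.9]{Mattila},
\begin{equation}\label{eq:compar}
C^{-1}\HM\mr E\le\mu\le C\HM\mr E .
\end{equation}

\section{Approximation of $E$ by quasiminimal sets without boundary}

We recall what we need from the work of David and Semmes. An Ahlfors regular set $F$ satisfies the \emph{weak geometric lemma} if the following holds for each $\eta>0$. Let $\mathcal{B}_\eta$ be the set of pairs $(y,t)$ such that $F\cap B(y,t)$ is not within $\eta t$ of any $d$-plane. Then
\[
\int_{F\cap B(x,r)}\int_0^r\mathbf{1}_{\mathcal{B}_\eta}(y,t)\,\frac{dt}{t}\,d\HM(y)\le C(\eta)r^d
\qquad(x\in F,\ 0<r\le\diam F).
\]
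The set $F$ has \emph{big projections} if, for $y\in F$ and $t\le\diam F$, the orthogonal projection of $F\cap B(y,t)$ on some $d$-plane has measure at least $C^{-1}t^d$.

\begin{theorem}[David--Semmes]\label{thm:DS}
In each of the following statements, the constants in the conclusion depend only on $n$ and on the constants in the hypothesis.
\begin{enumerate}[label=\emph{(\alph*)},itemsep=0pt]
\item \cite[Theorem 2.11]{DS00} Let $F$ be closed, of locally finite measure, and let $y\in F^*$. Suppose that $\HM(F\cap W)\le M'\HM(\phi(F\cap W))$ for every Lipschitz map $\phi$ of $\R^n$ such that $W\cup\phi(W)$ is relatively compact in $B(y,3\varrho)$, where $W=\{\phi\ne\id\}$. Then there is a compact Ahlfors regular set $G$ with BPLG such that $F^*\cap B(y,\varrho)\subseteq G\subseteq F^*\cap B(y,2\varrho)$.
\item \cite[Part I]{DS93} Let $F$ be Ahlfors regular. Suppose that for $y\in F$ and $t\le\diam F$ there is an Ahlfors regular set $G$ with BPLG, with uniform constants, such that $\HM(F\cap G\cap B(y,t))\ge C^{-1}t^d$. Then $F$ is uniformly rectifiable, and so satisfies the weak geometric lemma.
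\item \cite[Theorem 1.14]{DSQ} An Ahlfors regular set which satisfies the weak geometric lemma and has big projections has BPLG.
\end{enumerate}
\end{theorem}

Statements (b) and (c) are usually given for unbounded sets. The compact case follows by adding a $d$-plane whose distance to the set is comparable to its diameter.

\begin{proposition}\label{pr:piece}
Let $x\in E$ and let $B(x,2r)$ be admissible. There is a compact Ahlfors regular set $G$ with BPLG, with constants depending only on $n$, $M$ and $\Lambda$, such that
\[
\HM(E\cap G\cap\cB(x,r))\ge cr^d .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the grids.} Let $\mathcal{R}$ be a grid of side $\ell=\eta r$, and $\mathcal{Q}$ its subdivision of side $\varepsilon=2^{-i}\ell$. Let $X$ be the union of the heavy faces $T$ with $\widehat T\subseteq B(x,r)$. Apply Corollary \ref{co:heavy} with $s=r/2$ and $t=r$. By Lemmas \ref{le:upper} and \ref{le:lower}, we can fix $\eta$ and $h_0$ so small that
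\begin{equation}\label{eq:nocollapse}
\HM(\psi(X))\ge c_3r^d\quad\text{for every $\mathcal{R}$-cellular map }\psi .
\end{equation}
This holds for all $i$ and for every position of $\mathcal{R}$. The sets $\widehat T$ have bounded overlap, so $\HM(X)\le C\mu(B(x,r))\le C_3r^d$. Also, $X$ lies within $2\sqrt n\,\varepsilon$ of $E$.

Let $Z_\tau$ be the set of points within $\tau\ell$ of the boundary of a cube of $\mathcal{R}$. By averaging over translations, we can position $\mathcal{R}$ so that $\mu(B(x,r)\cap Z_{2\tau})\le4n\tau\mu(B(x,r))$. Take $i$ so large that $2\sqrt n\,\varepsilon<\tau\ell$. Then $\HM(X\cap Z_\tau)\le C\tau r^d$, again by bounded overlap. We fix the constant $\tau$ so that
\begin{equation}\label{eq:layer}
\HM(X\cap Z_\tau)\le c_3r^d/4 .
\end{equation}

\emph{Step 2: a penalized minimizer.} Let $Y$ be the union of the cubes of $\mathcal{R}$ that meet $B(x,r)$. Let $\mathscr{F}$ be the class of sets $F\subseteq Y$ which are unions of faces of $\mathcal{Q}$ of dimension at most $d$, and which contain $\psi(X)$ for some $\mathcal{R}$-cellular map $\psi$. This class is finite and contains $X$. Put $\kappa=1+4C_3/c_3$, and let $F$ minimize
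\[
J(F)=\HM(F\cap X)+\kappa\,\HM(F\setminus X)
\]
in $\mathscr{F}$. From $J(F)\le J(X)$ we get $\HM(F\setminus X)\le c_3r^d/4$. Together with \eqref{eq:nocollapse} and \eqref{eq:layer}, this gives $\HM(F\cap X\setminus Z_\tau)\ge c_3r^d/2$.

Put $\varrho=\tau\ell/6$. The set $F^*\cap X\setminus Z_\tau$ can be covered by a bounded number of balls of radius $\varrho$ centered on it. Hence there is $y\in F^*\cap X\setminus Z_\tau$ with
\begin{equation}\label{eq:ballpiece}
\HM(F^*\cap X\cap B(y,\varrho))\ge c_4r^d .
\end{equation}

\emph{Step 3: $F$ is quasiminimal in $B(y,3\varrho)$.} This ball lies in a cube $R$ of $\mathcal{R}$, at distance greater than $\sqrt n\,\varepsilon$ from $\partial R$. Let $\phi$ and $W$ be as in Theorem \ref{thm:DS}(a). Apply Lemma \ref{le:FF} to the grid $\mathcal{Q}$, with $V$ the interior of $R$, $A=\phi(F\cap R)$ and $A'=\phi(F\cap W)$. Then $f$ fixes $F\setminus W$, and $f(A')\subseteq\Sk^d\cap V$.

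Let $F'$ be the union of $F\setminus V$, of $\Sk^{d-1}\cap R$, and of the $d$-faces contained in $f(A)$. It contains $g(f(\phi(F)))$, and $g\circ f\circ\phi$ is $\mathcal{R}$-cellular. Thus $F'\in\mathscr{F}$. Moreover
\[
F'\subseteq(F\setminus W)\cup f(A')\cup\Sk^{d-1}.
\]
Since $J$ is a measure, $J(F)\le J(F')$ implies $J(F\cap W)\le J(f(A'))$. Therefore
\[
\HM(F\cap W)\le\kappa\,\HM(f(A'))\le2^nC_0\kappa\,\HM(\phi(F\cap W)).
\]
So Theorem \ref{thm:DS}(a) applies, with a constant independent of $i$. It gives a set $G_i$, and by \eqref{eq:ballpiece} the compact set $K_i=G_i\cap X$ has measure at least $c_4r^d$.

\emph{Step 4: the limit $i\to\infty$.} The sets $G_i$ lie in a fixed ball, and their diameters are comparable to $r$. Along a subsequence, $G_i\to G$ and $K_i\to K$ in Hausdorff distance, and $K\subseteq E\cap G\cap\cB(x,r)$. A weak limit of the measures $\HM\mr G_i$ is an Ahlfors regular measure with support $G$, so $G$ is Ahlfors regular.

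A finite cover of $K$ by open balls of radii $t_j$ also covers $K_i$ for large $i$. By the regularity of $G_i$, it satisfies $C\sum_jt_j^d\ge\HM(K_i)$. Hence $\HM(K)\ge cr^d$.

The same reasoning shows that $G$ has BPLG. Given $z\in G$ and $t\le\diam G$, choose points $z_i\in G_i$ converging to $z$, and graphs $\Gamma_i$ with $\HM(G_i\cap\Gamma_i\cap\cB(z_i,t/2))\ge ct^d$. A subsequence of the $\Gamma_i$ converges locally to a graph $\Gamma$ with the same Lipschitz bound. The covering argument gives $\HM(G\cap\Gamma\cap B(z,t))\ge c't^d$.
\end{proof}

\section{Projections of $E$ in flat balls}

A flat piece of $E$ may have holes, because the boundary can keep them open. The next lemma shows that they cannot be everywhere.

\begin{lemma}\label{le:flat}
There is a constant $\eta_0\in(0,1)$ with the following property. Let $y\in E$, let $B(y,2t)$ be admissible, and let $0<\ell\le\eta_0t$. Let $P$ be a $d$-plane with $\dist(z,P)<\ell$ for all $z\in E\cap\cB(y,t)$, and let $\pi$ be the orthogonal projection onto $P$. Then any grid of side $\ell$ in $P$ has a cube $T$ such that
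\begin{equation}\label{eq:full}
\pi_\#\big(\mu\mr\cB(y,t)\big)\ge\HM\mr T .
\end{equation}
In particular $T\subseteq\pi(E\cap\cB(y,t))$.
\end{lemma}
\begin{proof}
Write $B=\cB(y,t)$, and suppose that \eqref{eq:full} fails for every $T$. We claim that
\begin{equation}\label{eq:hole}
\limsup_k\HM(T\cap\pi(E_k\cap B))<\ell^d\quad\text{for every cube $T$ of the grid}.
\end{equation}
Otherwise $\HM(T\setminus\pi(E_k\cap B))\to0$ along a subsequence. As $\pi$ is $1$-Lipschitz, each compact set $D\subseteq T$ then satisfies
\[
\mu(B\cap\pi^{-1}(D))\ge\limsup_k\mu_k(B\cap\pi^{-1}(D))\ge\HM(D),
\]
which is \eqref{eq:full}.

Extend the grid to $\R^n$, so that $P\subseteq\Sk^d$. Let $p$ move each point orthogonally toward $P$ by the distance $\min\{\ell,\dist(z,P)\}$. This map is $1$-Lipschitz, and equals $\pi$ within distance $\ell$ of $P$. The compact set $B\cap\{\dist(\cdot,P)\ge\ell\}$ misses $E$, so its $\mu_k$ measure tends to $0$. Hence $p(E_k\cap B)$ is contained in $\pi(E_k\cap B)$, up to a set whose measure tends to $0$.

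By \eqref{eq:hole}, every $d$-face now satisfies \eqref{eq:light} with $\varepsilon=\ell$. Apply Proposition \ref{pr:main} with $X=\emptyset$ and $s=t/2$. With Lemmas \ref{le:upper} and \ref{le:lower}, it gives $ct^d\le(C\eta_0+h)t^d$. This is false if $\eta_0$ and $h_0$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We prove the conclusion for $E=\spt\mu$, which includes the case of a constant sequence. Put
\[
F_0=E\cap B(x,r),\qquad F_{i+1}=\{z\in E:\dist(z,F_i)<2^{-i-1}r\},\qquad F=\overline{\textstyle\bigcup_iF_i}.
\]
Then $E\cap B(x,r)\subseteq F\subseteq E\cap\cB(x,2r)$.

Let $y\in F$ and $0<t\le4r$. Choose $i\ge0$ with $2^{-i}r\le t/4<2^{1-i}r$. Since $\dist(y,F_i)\le2^{-i}r$, there is $z\in F_i$ with $|z-y|\le t/2$. Then
\begin{equation}\label{eq:inside}
B(z,t/16)\subseteq B(y,t)\quad\text{and}\quad E\cap B(z,t/16)\subseteq F .
\end{equation}
By Lemmas \ref{le:upper} and \ref{le:lower} and by \eqref{eq:compar}, $F$ is Ahlfors regular. Proposition \ref{pr:piece}, applied to $B(z,t/32)$, verifies the hypothesis of Theorem \ref{thm:DS}(b). So $F$ is uniformly rectifiable and satisfies the weak geometric lemma.

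The Carleson estimate in the weak geometric lemma provides a ball $B(w,2s)\subseteq B(z,t/16)$, with $w\in F$ and $s\ge ct$, in which $F$ lies within $\eta_0s/2$ of a $d$-plane. In this ball $F=E$, by \eqref{eq:inside}. Lemma \ref{le:flat} shows that the projection of $F\cap B(y,t)$ on that plane contains a cube of side $\eta_0s$. Thus $F$ has big projections, and Theorem \ref{thm:DS}(c) finishes the proof.
\end{proof}

\section{Limits of sliding quasiminimal sets}\label{sec:limit}

We now know that $E=\spt\mu$ is rectifiable and locally Ahlfors regular.

\begin{lemma}\label{le:lsc}
We have $\HM\mr E\le\mu$.
\end{lemma}
\begin{proof}
At almost every $x\in E$, the set $E$ has density $1$ and an approximate tangent plane $P$ through $x$. By Ahlfors regularity, the dilations of $E$ about $x$ converge to $P$ locally in Hausdorff distance. Let $\omega_d$ be the volume of the unit ball of $\R^d$. By differentiation of measures, it is enough to show at such a point that
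\begin{equation}\label{eq:dens}
\liminf_{r\to0}\frac{\mu(\cB(x,r))}{\omega_dr^d}\ge1 .
\end{equation}

Fix integers $q\ge4/\eta_0$ and $j_1>j_0\ge1$. Consider nested grids in $P$, of sides $\ell_j=q^{-j}r$. For small $r$, every point of $E\cap\cB(x,r)$ is at distance less than $\ell_{j_1}$ from $P$, and every point of $P\cap\cB(x,r)$ is at distance less than $\ell_{j_1}$ from $E$. Put $\nu=\pi_\#(\mu\mr\cB(x,r))$, where $\pi$ projects onto $P$.

Let $S\subseteq B(x,r)$ be a cube of side $\ell_j$, with $j_0\le j<j_1$. Take $y\in E$ within $\ell_{j_1}$ of its center. Then $\cB(y,\ell_j/4)$ lies in $\cB(x,r)$ and projects into $S$. Lemma \ref{le:flat}, with $t=\ell_j/4$ and $\ell=\ell_{j+1}$, gives a subcube $T\subseteq S$ of side $\ell_{j+1}$ on which $\nu\ge\HM$.

Hence $\nu\ge\HM$ on each cube of side $\ell_{j_0}$ contained in $B(x,r)$, apart from a proportion $(1-q^{-d})^{j_1-j_0}$ of it. These cubes fill $P\cap B(x,r)$ apart from a proportion $Cq^{-j_0}$. Letting $r\to0$, then $j_1\to\infty$, then $j_0\to\infty$, we obtain \eqref{eq:dens}.
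\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
It remains to prove \eqref{eq:limit}. Choose $B'=B(x,r')$, with $r'<r$ close to $r$, so that $\mu(\partial B')=0$ and $\{\varphi_t\}$ is a sliding deformation in $B'$. Let $\theta>0$. By rectifiability and \eqref{eq:compar}, there are finitely many disjoint compact sets $K_i\subseteq E\cap B'$, each contained in a rotated $1$-Lipschitz graph $\Gamma_i$, whose union $K$ satisfies $\mu(B'\setminus K)<\theta$. Fix $s<r'$ with $K\subseteq B(x,s)$.

Let $q_i$ be the vertical projection onto $\Gamma_i$. For small $a>0$, put
\[
\chi_i=\min\{1,(2-a^{-1}\dist(\cdot,K_i))_+\},\qquad p=\id+\sum_i\chi_i\,(q_i-\id).
\]
The supports of the $\chi_i$ are disjoint and $|q_i(z)-z|\le3\dist(z,K_i)$. So $p$ is $10$-Lipschitz and $|p-\id|\le6a$. It sends the open $a$-neighborhood $N_a$ of $K$ into
\[
\Sigma_a=\bigcup_i\{z\in\Gamma_i:\dist(z,K_i)\le4a\}.
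\]
Let $\rho_1$ be given by Lemma \ref{le:retract}, with $\delta=6a$. For small $a$, Lemma \ref{le:correct} shows that $\varphi_1\circ\rho_1\circ p$ is the final map of a sliding deformation in $B'$.

Let $K^a$ be the set of points of $K$ fixed by $\rho_1$. The image of $E_k\cap B'$ under this final map is contained in
\[
\varphi_1(K)\ \cup\ \varphi_1(\rho_1(\Sigma_a\setminus K^a))\ \cup\ \varphi_1(\rho_1(p(E_k\cap B'\setminus N_a))).
\]
Also $\limsup_k\mu_k(\overline{B'}\setminus N_a)\le\theta$. We apply the quasiminimality of $E_k$ and let $k\to\infty$. This gives
\[
\mu(B')\le M\HM(\varphi_1(E\cap B))+M(10\Lambda\Lip\varphi_1)^d\big(\HM(\Sigma_a\setminus K^a)+\theta\big)+hr^d .
\]
As $a\to0$, the sets $\Sigma_a$ decrease to $K$, and $\HM(K\setminus K^a)\to0$ by Lemma \ref{le:retract}(3). We let $a\to0$, then $\theta\to0$, then $r'\to r$, and obtain \eqref{eq:limit}.

With Lemma \ref{le:lsc}, this shows that $E$ is $(M,h)$ sliding quasiminimal. If $M=1$ and $h=0$, the identity deformation gives $\mu(B)\le\HM(E\cap B)$ for all admissible balls. Hence $\mu=\HM\mr E$.
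\end{proof}

\section{Existence for Plateau problems with a sliding boundary}

Let $L\subseteq\Omega$ be compact Lipschitz neighborhood retracts in $\R^n$. We take $U=\R^n$ and $\mathcal{L}=\{L,\Omega\}$, which is of type (A).

\begin{corollary}\label{co:direct}
Let $\mathscr{C}$ be a class of compact subsets of $\Omega$ which is stable under sliding deformations, with $m=\inf\{\HM(F):F\in\mathscr{C}\}<\infty$. Every minimizing sequence has a subsequence with $\HM\mr E_k\rightharpoonup\HM\mr E$. Here $E\subseteq\Omega$ is a compact sliding minimal set with $\HM(E)=m$, and is either empty or Ahlfors regular with BPLG.
\end{corollary}
\begin{proof}
Pass to a subsequence whose measures converge. For a sliding deformation in $B$,
\[
m\le\HM(\varphi_1(E_k))\le\HM(E_k\setminus B)+\HM(\varphi_1(E_k\cap B)).
\]
So the sequence is $(1,0)$ quasiminimizing, with $e_k=\HM(E_k)-m$. Apply Theorems \ref{thm:limit} and \ref{mainthm}, and use the compactness of $\Omega$.
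\end{proof}

This applies to the sliding competitors of a given set, which form the class considered in \cite{DavidPlateau} and \cite{Fang}. For homological classes we can also show that $E$ is a competitor.

Let $\mathbb{G}$ be an abelian group, and $\Gamma$ any subset of the singular homology group $H_d(\Omega,L;\mathbb{G})$. A compact set $F\subseteq\Omega$ \emph{carries} $\Gamma$ if, for every open neighborhood $O$ of $F\cup L$ in $\Omega$, the image of $H_d(O,L;\mathbb{G})$ contains $\Gamma$. When $\Omega$ is a ball, this is Reifenberg's spanning condition \cite{Reifenberg}. Existence theorems for problems of this kind are proved in \cite{Reifenberg,FangReif,Liang,HP}. The new part of the following statement is the regularity, which holds also at the points of $L$ and of $\partial\Omega$.

\begin{theorem}\label{thm:plateau}
Let $\Gamma$ contain a nonzero class. Among the compact sets that carry $\Gamma$, there is one of least $\HM$ measure which is Ahlfors regular and has big pieces of Lipschitz graphs. Moreover, if $F$ minimizes $\HM(F\setminus L)$ among the sets that carry $\Gamma$, then the support of $\HM\mr(F\setminus L)$ is such a minimizer.
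\end{theorem}
\begin{proof}
We omit the coefficients. A sliding deformation is a homotopy of the pair $(\Omega,L)$. So the class $\mathscr{C}$ of sets that carry $\Gamma$ is stable under sliding deformations.

Take a grid of small side $\varepsilon$. Let $X_\Omega$ and $X_L$ be the unions of the cubes that meet $\Omega$ and $L$ respectively. Lemma \ref{le:retract}, for a large ball and $\delta=\sqrt n\,\varepsilon$, gives a Lipschitz map
\[
\rho_1:(X_\Omega,X_L)\to(\Omega,L),\qquad|\rho_1-\id|\le C\varepsilon .
\]
If $\iota:(\Omega,L)\to(X_\Omega,X_L)$ is the inclusion, then $\rho_1\circ\iota$ is homotopic to the identity of $(\Omega,L)$. By cellular homology, $\rho_1(\Sk^d\cap X_\Omega)$ carries every class. Hence $m<\infty$.

Let $E_k$ and $E$ be as in Corollary \ref{co:direct}. We show that $E$ carries $\Gamma$. Let $O$ be a neighborhood of $E\cup L$ in $\Omega$. Let $Y_0$ be the union of the cubes of $X_\Omega$ at distance at most $\sqrt n\,\varepsilon$ from $E\cup L$. Then $X_L\subseteq Y_0$, and $\rho_1(Y_0)\subseteq O$ if $\varepsilon$ is small. Put $Y=Y_0\cup(\Sk^{d-1}\cap X_\Omega)$.

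Apply Lemma \ref{le:FF} with $A=A'=E_k$ and $V\supseteq X_\Omega$, and put $\Phi_k=g\circ f$. A $d$-face $T$ contained in $f(E_k)$ satisfies $\varepsilon^d\le2^nC_0\,\HM(E_k\cap\widehat T)$. For large $k$, this forces $\widehat T$ to meet $E$. So $\Phi_k(E_k\cup L)\subseteq Y$. As $\Phi_k$ preserves cubes, it is homotopic to $\iota$ as a map of pairs.

The subcomplex $Y$ is a deformation retract of an open neighborhood $Y'$ in $X_\Omega$, and $\Omega\cap\Phi_k^{-1}(Y')$ is a neighborhood of $E_k\cup L$. Hence, for $\gamma\in\Gamma$, the class $\iota_*\gamma=(\Phi_k)_*\gamma$ comes from $H_d(Y,X_L)$. Since $Y$ is obtained from $Y_0$ by adding cells of dimension less than $d$, we have $H_d(Y,Y_0)=0$. So $\iota_*\gamma$ comes from $H_d(Y_0,X_L)$. Applying $\rho_1$, we see that $\gamma$ comes from $H_d(O,L)$.

Thus $E$ carries $\Gamma$ and is a minimizer. It is not empty: otherwise the same argument would apply with $Y_0=X_L$, and would give $\Gamma=\{0\}$.

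Finally, let $F$ minimize $\HM(F\setminus L)$, so that $\HM(F\setminus L)\le m$. Take $\rho_1$ from the proof of Lemma \ref{le:retract}, for a large ball and a small $\delta$. It fixes the points of $\Omega$ at distance at least $2\delta$ from $L$, and sends those at distance at most $\delta$ into $L$. The compact set
\[
F_\delta=\rho_1(\{z\in F:\dist(z,L)\ge\delta\})
\]
carries $\Gamma$, because $F_\delta\cup L=\rho_1(F)\cup L$. Its symmetric difference with $F\setminus L$ has measure at most
\[
(1+\Lambda^d)\,\HM(\{z\in F:0<\dist(z,L)\le2\delta\}),
\]
which tends to $0$ with $\delta$. Hence the sets $F_\delta$ form a minimizing sequence in $\mathscr{C}$, whose measures converge to $\HM\mr(F\setminus L)$. The first part of the proof applies to this sequence.
\end{proof}

\end{document}
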